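\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\F{{\mathbb F}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\A{{\mathbb A}}
\def\D{{\mathcal D}}
\def\LL{{\mathcal L}}

\title{On supersingular points of non--special varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{center} Annotation. \end{center}

{\it\small
We show that an irreducible plane curve of bounded degree over $\overline{\F}_p$ has $O(p^{2/3})$ points whose coordinates are both supersingular $j$--invariants, unless it is modular or parallel to an axis. We obtain the same saving $p^{1/3}$ in every dimension. We also prove that an $r$--dimensional subvariety of $\mathcal A_g$ which is not weakly special has $o(p^r)$ superspecial points modulo $p$.
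}

\section{Introduction}

Let $p$ be a prime, $k=\overline{\F}_p$, and let $S\subset \F_{p^2}$ be the set of supersingular $j$--invariants, so that $|S|=p/12+O(1)$. Which algebraic relations can hold for many pairs of elements of $S$? A plane curve of degree $d$ contains at most $d|S|$ points of $S^2$. The order $p$ is attained by some horizontal and vertical lines, and by the curves $\Phi_N(x,y)=0$, where $\Phi_N$ is the classical modular polynomial. Call an irreducible curve {\it special} if it is parallel to an axis or if some $\Phi_N$ with $p\nmid N$ vanishes on it. The problem is to decide whether other curves can have as many supersingular points.

This is a question of Andr\'e--Oort type. Over $\C$, Andr\'e \cite{An} proved that a non--special curve has finitely many points with two CM coordinates. His theorem has no literal analogue over $k$, where every elliptic curve has complex multiplication. Assuming GRH, Edixhoven and Richard \cite{ER} proved a variant for reductions of whole Galois orbits of CM points. For the number of supersingular points we know of no earlier bound better than the trivial $O(p)$, even for the line $y=x+1$. Our main result is the following.

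\begin{theorem}\label{t:main}
Let $X\subset\A^2_k$ be an irreducible non--special curve of degree at most $d$. Then
$$ |X\cap S^2|\ll_d p^{2/3}\,. $$
\end{theorem}

The closest earlier results concern multiplicative subgroups $\Gamma\subset\F_p^*$. Garc\'ia and Voloch \cite{GV} showed that $|\Gamma\cap(\Gamma+1)|\ll|\Gamma|^{2/3}$ for $|\Gamma|<p^{3/4}$, see also \cite{HBK}. Corvaja and Zannier \cite{CZ} treated general curves in a two--dimensional torus. Theorem \ref{t:main} is a modular counterpart of these bounds.

In section \ref{sec:gen} we extend Theorem \ref{t:main} to subvarieties of $\A^n$, and then pass to the moduli space $\mathcal A_g$ of principally polarized abelian varieties with symplectic level $3$ structure. A point of $\mathcal A_g(k)$ is {\it superspecial} if the abelian variety is isomorphic to a product of supersingular elliptic curves. The number of such points has order $p^{\dim\mathcal A_g}$, see \cite{Ek}. Recall that the {\it weakly special} subvarieties of $\mathcal A_g$ are the totally geodesic ones \cite{Mo}.

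\begin{theorem}\label{t:Ag}
Let $V\subset\mathcal A_g$ be an irreducible subvariety over $\overline{\Q}$ of dimension $r\ge1$ which is not weakly special. Let $V_p$ be its reduction at any place above $p$. Then $V_p$ has $o(p^r)$ superspecial points as $p\to\infty$.
\end{theorem}

Both proofs use Stepanov's method \cite{St}. Mit'kin \cite{Mi} and Heath--Brown \cite{HB} applied it to polynomials satisfying a differential equation, see also \cite{GW}. Here the equation is Igusa's equation for the Hasse invariant. The main point is to understand when the auxiliary function vanishes identically. We first intersect a polynomial with its derivative along a vector field, which is a standard step in zero estimates (compare \cite{Le} in characteristic $p$). Then we use the $p$--curvature to reduce a relation of degree up to $p^{1/3}$ to a bilinear one. The bilinear relation leads to Jacobi's differential equation for modular correspondences. In Theorem \ref{t:Ag} the non--vanishing comes from monodromy in characteristic zero. Jets of period maps were reduced modulo $p$ earlier by Urbanik \cite{Ur}, who studied loci of positive dimension.

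\section{Notation}\label{sec:not}

Let $p>3$ and put
$$ H(x)=\sum_{i=0}^{(p-1)/2}\binom{(p-1)/2}{i}^2x^i,\qquad
J(x)=\frac{256(x^2-x+1)^3}{x^2(1-x)^2},\qquad
I(x)=\frac{x^2-x+1}{4x^2(1-x)^2}\,. $$
By results of Deuring and Igusa (see \cite[Theorem V.4.1]{Si} and its proof), $J(x)\in S$ exactly when $H(x)=0$, the roots of $H$ are simple and different from $0,1$, and
$$ x(1-x)H''+(1-2x)H'-H/4=0\,. $$
Hence the polynomial $f=(x(1-x))^{(p+1)/2}H$ satisfies $f''+If=0$. The rational function $f'/f$ has degree $(p+3)/2$, and it has a pole at each root of $H$.

Let $Y\subset \A^2_k$ be an irreducible curve of degree at most $n$ on which both coordinates $\lambda,\mu$ are non--constant. In statements about $Y$ we assume that $p$ is large in terms of $n$, and the constants in $\ll$ and $O$ depend only on $n$. Put $L=k(Y)$. Both $\lambda$ and $\mu$ are separating elements of $L$. We write $\partial=d/d\lambda$ and $\mu'=\partial\mu\neq0$. Note that $\partial^p=0$.

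The {\it height} of a nonzero vector $a=(a_i)$ over $L$ is
$$ h(a)=-\sum_P\min_i{\rm ord}_P\,a_i\ge0\,, $$
where $P$ runs over the places of $L$. For $x\in L$ put $h(x)=h(1,x)$. The height of a polynomial is the height of its vector of coefficients. By Gauss's lemma it is additive on products. In particular, for $x\in L$,
\begin{equation}\label{f:root}
 R\in L[U]\setminus\{0\},\quad R(x)=0\quad\Longrightarrow\quad h(x)\le h(R)\,.
\end{equation}
Write $\LL(B)$ for the Riemann--Roch space of a divisor $B\ge0$. Its dimension is at most $\deg B+1$, and a vector with entries in $\LL(B)$ has height at most $\deg B$. Conversely, if one entry of $a$ is $1$, then all its entries lie in some $\LL(B)$ with $\deg B=h(a)$.

Choose a divisor $\Delta\ge0$ such that $\LL(\Delta)$ contains $\lambda$, $I(\lambda)$, $\mu'$ and $\mu'I(\mu)$, and such that the multiplicity of $\Delta$ at each zero $P$ of $d\lambda$ exceeds ${\rm ord}_P\,d\lambda$. The genus of $L$ is $O(1)$, so we can take $\deg\Delta=O(1)$. For $e\ge0$ and $B\ge0$ we have
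\begin{equation}\label{f:Delta}
 \partial\LL(e\Delta)\subset\LL((e+1)\Delta)\,,\qquad \partial\LL(B)\subset\LL(2B+\Delta)\,.
\end{equation}

Finally, put $u=(f/f')(\lambda)$ and $w=(f/f')(\mu)$. Then
\begin{equation}\label{f:uw}
 p/2\le h(u),h(w)\le np\,,\qquad \partial u=1+I(\lambda)u^2\,,\qquad \partial w=\mu'(1+I(\mu)w^2)\,.
\end{equation}
A place is {\it supersingular} if $H(\lambda)$ and $H(\mu)$ vanish there. At such a place $u=w=0$. Consider the derivation
$$ \D=\partial+(1+I(\lambda)U^2)\frac{\partial}{\partial U}+\mu'(1+I(\mu)W^2)\frac{\partial}{\partial W} $$
of $L(U,W)$. By (\ref{f:uw}), $\partial(Q(u,w))=(\D Q)(u,w)$ for every $Q\in L[U,W]$.

\section{On supersingular points of plane curves}

Throughout this section $K=\lfloor p^{1/3}/2\rfloor$. We begin by describing the relations of small height between $u$ and $w$.

\begin{lemma}\label{l:rel}
Let $G\in L[U,W]$ be irreducible, of degree at most $K$ in each variable, with $h(G)\le K^2$. If $G(u,w)=0$, then $G$ has bidegree $(1,1)$.
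\end{lemma}
\begin{proof}
Let $(s,t)$ be the bidegree of $G$. By (\ref{f:root}) and (\ref{f:uw}) we have $s,t\ge1$. We claim:

\smallskip
$(*)$ {\it if $G_1\ne0$ has degree at most $K$ in each variable, $h(G_1)\le2K^2+\deg\Delta$ and $G_1(u,w)=0$, then $G$ divides $G_1$.}
\smallskip

\noindent Otherwise the resultant $R\in L[U]$ of $G$ and $G_1$ with respect to $W$ is nonzero, and it vanishes at $u$. It is homogeneous of degree at most $K$ in the coefficients of each of the two polynomials. Therefore
$$ h(u)\le h(R)\le K(3K^2+\deg\Delta)<p/2\,, $$
contrary to (\ref{f:uw}).

Scale $G$ so that one coefficient is $1$, and put
$$ G_1=\D G-(sI(\lambda)U+t\mu'I(\mu)W)\,G\,. $$
The terms of degree $s+1$ in $U$ and of degree $t+1$ in $W$ cancel, so $G_1$ has bidegree at most $(s,t)$. By (\ref{f:Delta}), either $G_1=0$ or $(*)$ applies to it. In both cases $G_1\in L\cdot G$.

Now take the new variables
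$$ Z_1=\frac{uU}{f(\lambda)^2(u-U)}\,,\qquad Z_2=\frac{wW}{f(\mu)^2(w-W)}\,. $$
For $\delta=U^{-1}-u^{-1}$ we have $\D\delta=-\delta(\delta+2/u)$ and $Z_1=f(\lambda)^{-2}\delta^{-1}$. This gives $\D Z_1=f(\lambda)^{-2}$, and in the same way $\D Z_2=\mu'f(\mu)^{-2}$. The $p$-th power of $\D$ is a derivation vanishing on $L$. Thus
$$ \D^p=\alpha_1\frac{\partial}{\partial Z_1}+\alpha_2\frac{\partial}{\partial Z_2}\,,\qquad \alpha_1=\partial^{p-1}\bigl(f(\lambda)^{-2}\bigr),\quad \alpha_2\in L\,. $$
We have $f(\lambda)^{-2}=(\lambda(1-\lambda))^{-p}\varphi$, where $\varphi=1/(\lambda(1-\lambda)H(\lambda)^2)$. As a rational function of $\lambda$, $\varphi$ has a simple pole at $0$, so $\partial^{p-1}\varphi$ has a pole of order $p$ there. Hence $\alpha_1\ne0$.

Write $G=(u-U)^s(w-W)^t\,\widetilde G(Z_1,Z_2)$. The polynomial $\widetilde G$ has bidegree exactly $(s,t)$, since neither $u-U$ nor $w-W$ divides $G$. From $G_1\in L\cdot G$ and
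$$ \frac{\D(u-U)}{u-U}=I(\lambda)(u+U)\,,\qquad \frac{\D(w-W)}{w-W}=\mu'I(\mu)(w+W) $$
we get $\D\widetilde G\in L\cdot\widetilde G$, and so $\D^p\widetilde G\in L\cdot\widetilde G$. But $\D^p$ lowers the total degree in $Z_1,Z_2$, whence $\D^p\widetilde G=0$. Since $s+t<p$, it follows that $\widetilde G$ is a polynomial in $\ell=\alpha_1Z_2-\alpha_2Z_1$. As $s,t\ge1$, its degree in $\ell$ is $s=t$.

Thus $G$ is a form of degree $s$ in the two polynomials $(u-U)(w-W)$ and $(u-U)(w-W)\ell$. Both vanish at $(u,w)$. If $s\ge2$, then $\partial G/\partial U$ vanishes at $(u,w)$ as well. This derivative is nonzero, has height at most $h(G)$, and is not divisible by $G$, which contradicts $(*)$. So $s=t=1$.
\end{proof}

Next we construct the auxiliary function. Put $\kappa=\partial\mu'/\mu'$, and let $\{\mu,\lambda\}=\partial\kappa-\kappa^2/2$ be the Schwarzian derivative.

\begin{proposition}\label{p:main}
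Either $L$ has $O(p^{2/3})$ supersingular places, or Jacobi's equation
\begin{equation}\label{f:Jacobi}
 \{\mu,\lambda\}=2I(\lambda)-2\mu'^2I(\mu)
\end{equation}
holds on $Y$.
\end{proposition}
\begin{proof}
Put $M=\lfloor K^2/(3\deg\Delta)\rfloor$. We look for a nonzero polynomial
$$ Q=\sum_{i,j=0}^Kq_{ij}(\lambda)U^iW^j\,,\qquad q_{ij}\in k[\lambda],\quad\deg q_{ij}\le M\,, $$
such that
\begin{equation}\label{f:cond}
 (\D^\nu Q)(0,0)=0\quad\mbox{in } L\,,\qquad 0\le\nu<M\,.
\end{equation}
By (\ref{f:Delta}) the coefficients of $\D^\nu Q$ lie in $\LL((M+\nu)\Delta)$. So (\ref{f:cond}) amounts to at most $M(2M\deg\Delta+1)\le MK^2$ homogeneous linear equations over $k$. There are $(M+1)(K+1)^2$ unknowns, hence $Q$ exists. Also $h(Q)\le M\deg\Delta\le K^2$.

Let $\Psi=Q(u,w)$, and let $P$ be a supersingular place outside $\Delta$. The coefficients of $\D^\nu Q$ are regular at $P$ and $u(P)=w(P)=0$. By (\ref{f:cond}), the function $\partial^\nu\Psi=(\D^\nu Q)(u,w)$ vanishes at $P$ for all $\nu<M$. Since $\lambda-\lambda(P)$ is a local parameter and $M<p$, we get ${\rm ord}_P\Psi\ge M$. If $\Psi\ne0$, the number of supersingular places is therefore at most
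$$ \deg\Delta+\frac{M\deg\Delta+K(h(u)+h(w))}{M}\ll\frac pK\ll p^{2/3}\,. $$

Suppose that $\Psi=0$. Some irreducible factor $G$ of $Q$ vanishes at $(u,w)$, and $h(G)\le K^2$. By Lemma \ref{l:rel},
$$ G=g_0+g_1U+g_2W+g_3UW\,. $$
If $g_0\ne0$, scale $G$ so that $g_0=1$. Then every supersingular place is a pole of one of $g_1,g_2,g_3$, and there are at most $h(G)\le K^2$ such places.

It remains to consider $g_0=0$. Then $g_1g_2\ne0$ by irreducibility. Put $\xi=1/u$ and $\eta=\mu'/w$. Dividing $G(u,w)=0$ by $uw$, we obtain $\eta=a\xi+b$, where $a\ne0$ and $h(a),h(b)\ll K^2$. By (\ref{f:uw}),
$$ \partial\xi=-\xi^2-I(\lambda)\,,\qquad \partial\eta=-\eta^2+\kappa\eta-\mu'^2I(\mu)\,. $$
Substituting $\eta=a\xi+b$ gives
$$ (a^2-a)\xi^2+(\partial a+2ab-\kappa a)\xi+\bigl(\partial b+b^2-\kappa b-aI(\lambda)+\mu'^2I(\mu)\bigr)=0\,. $$
The three coefficients have height $O(K^2)$, while $h(\xi)\ge p/2$. By (\ref{f:root}) all of them vanish. The first gives $a=1$, the second gives $b=\kappa/2$, and then the third gives (\ref{f:Jacobi}).
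\end{proof}

Over $\C$ the algebraic solutions of (\ref{f:Jacobi}) are classically known to be modular. We recall the argument and transfer it to large characteristic.

\begin{lemma}\label{l:mod}
There is $N_0=N_0(n)$ with the following property. If $p>N_0$ and (\ref{f:Jacobi}) holds on $Y$, then $\Phi_N(J(\lambda),J(\mu))=0$ on $Y$ for some $N\le N_0$.
\end{lemma}
\begin{proof}
Suppose not. Then for every $i$ there is a curve $Y_i$ in characteristic $p_i>i$ on which (\ref{f:Jacobi}) holds and the conclusion fails for all $N\le i$. If $F=0$ is the equation of a curve, then $\mu'=-F_\lambda/F_\mu$. So (\ref{f:Jacobi}) says that $F$ divides a universal polynomial in $\lambda,\mu$ and the partial derivatives of $F$. For $\deg F\le n$ this is a first order condition on the coefficients of $F$. The same is true of irreducibility, of the non--constancy of $\lambda,\mu$, and of the conclusion for a fixed $N$. A non--principal ultraproduct of the fields $\overline{\F}_{p_i}$ is isomorphic to $\C$. Hence there is an irreducible complex curve, with $\lambda,\mu$ non--constant, on which (\ref{f:Jacobi}) holds and the conclusion fails for every $N$.

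Remove from its smooth model the points where $\lambda$ or $\mu$ is $0,1$ or $\infty$. On the universal cover, $\lambda$ and $\mu$ lift through the modular lambda function to holomorphic maps $\tau,\sigma$ into the upper half--plane, with $J(\lambda)=j(\tau)$ and $J(\mu)=j(\sigma)$. As $\lambda$ and $\mu$ are dominant, $\tau$ and $\sigma$ have dense images, and the deck group acts on them through subgroups $\Gamma_1,\Gamma_2$ of finite index in ${\rm PSL}_2(\mathbb Z)$.

We have $\{\tau,\lambda\}=2I(\lambda)$ and $\{\sigma,\mu\}=2I(\mu)$. By (\ref{f:Jacobi}) and the chain rule, $\{\sigma,\lambda\}=\{\tau,\lambda\}$. Thus $\sigma=\gamma\tau$ for a M\"obius map $\gamma$. This map preserves the upper half--plane, and $\gamma\Gamma_1\gamma^{-1}=\Gamma_2$. So it permutes the set ${\mathbb P}^1(\Q)$ of parabolic fixed points, and is given by a primitive integer matrix of some determinant $N>0$. Then $\Phi_N(j(\tau),j(\sigma))=0$, a contradiction.
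\end{proof}

The first part of the next statement contains Theorem \ref{t:main}.

\begin{corollary}\label{c:main}
Let $X\subset\A^2_k$ be an irreducible curve of degree at most $d$, not parallel to an axis, on which no $\Phi_N$ with $N\le N_0(12d)$ vanishes. Then $|X\cap S^2|\ll_dp^{2/3}$. In particular, for all $a,b\in k$ with $(a,b)\ne(1,0)$,
$$ |S\cap(aS+b)|\ll p^{2/3}\,. $$
Moreover, the equation $j_1+j_2=j_3+j_4$ has $O(p^{8/3})$ solutions in $S$, and every affine $\F_p$--line in $\F_{p^2}$ other than $\F_p$ contains $O(p^{2/3})$ elements of $S$.
\end{corollary}
\begin{proof}
We may assume that $p$ is large. The preimage of $X$ under $(\lambda,\mu)\mapsto(J(\lambda),J(\mu))$ is a curve of degree at most $12d$, and each of its components $Y$ dominates $X$. Every point of $X\cap S^2$ lies under a supersingular place of some $Y$. By Lemma \ref{l:mod}, equation (\ref{f:Jacobi}) fails on each $Y$, so Proposition \ref{p:main} gives the bound.

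For large $p$ the polynomials $\Phi_N$, $N\le N_0(12)$, are irreducible over $k$, and only $\Phi_1=x-y$ is linear. This gives the second claim, the case $a=0$ being trivial. The third follows from it on fixing $j_1$ and $j_3$. Finally, an $\F_p$--line other than $\F_p$ has an equation $x^p=ax+b$ with $a\neq0$, $(a,b)\ne(1,0)$, and $S$ is stable under $x\mapsto x^p$.
\end{proof}

\section{Generalizations}\label{sec:gen}

We start with relations among several supersingular invariants. Call a subvariety of $\A^n_k$ {\it special} if it is an irreducible component of a locus defined by equations of the forms $x_i=c$ and $\Phi_N(x_i,x_l)=0$, where $i\ne l$ and $p\nmid N$.

\begin{theorem}\label{t:An}
Let $V\subset\A^n_k$ be an irreducible non--special variety of dimension $r\ge1$ and degree at most $d$. Then
$$ |V\cap S^n|\ll_{n,d}p^{\,r-1/3}\,. $$
\end{theorem}
\begin{proof}
Put $N_0=N_0(12d)$ and assume that $p>N_0$. By B\'ezout's theorem and induction on dimension, any irreducible variety $V'$ has at most $\deg V'\cdot|S|^{\dim V'}$ points in $S^n$. So, at a cost of $O(p^{r-1})$, we may discard the zeros of any polynomial of bounded degree which does not vanish identically on $V$.

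Renumber so that $x_1,\dots,x_r$ are algebraically independent on $V$. For $l>r$ let $G_l(x_1,\dots,x_r,x_l)$ be the irreducible polynomial vanishing on $V$. It has degree at most $d$. Suppose that each $G_l$ either involves $x_l$ alone or divides some $\Phi_N(x_i,x_l)$ with $i\le r$, $N\le N_0$. The corresponding equations $x_l=c$ and $\Phi_N(x_i,x_l)=0$ define a locus finite over $\A^r$. Then $V$ is a component of this locus and is special. Hence we may fix $l$ such that $G=G_l$ involves one of the first $r$ variables, say $x_1$, and divides none of these $\Phi_N$.

Put $y=(x_2,\dots,x_r)$. We discard the zeros of the following polynomials:
\begin{itemize}
\item the leading coefficient of $G_m$ in $x_m$, for each $m>r$;
\item the leading coefficient of $G$ in $x_1$;
\item for each $N\le N_0$, one nonzero coefficient in $k[y]$ of ${\rm Res}_{x_l}(G,\Phi_N(x_1,x_l))$, regarded as a polynomial in $x_1$.
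\end{itemize}
None of them vanishes identically on $V$. Fix $y\in S^{r-1}$. For a remaining point with this $y$, the pair $(x_1,x_l)$ lies on a component of the plane curve $G(x_1,y,x_l)=0$. By the choice of the discarded polynomials, Corollary \ref{c:main} applies to this component. So there are $O(p^{2/3})$ such pairs, and for each pair every other coordinate has at most $d$ values. Summing over $y$ completes the proof.
\end{proof}

Now we turn to $\mathcal A_g$. Let $\mathcal H$ be the first de Rham cohomology of the universal abelian scheme, $\nabla$ its Gauss--Manin connection, and $E\subset\mathcal H$ the Hodge bundle. We need two known facts.

\smallskip
(a) In characteristic $p$ the conjugate filtration is a horizontal subbundle $D\subset\mathcal H$ of rank $g$. A point is superspecial if and only if $D=E$ at that point \cite{Oo}. Let $\theta$ be a vector field whose Kodaira--Spencer map $E\to\mathcal H/E$ is an isomorphism. Then the $p$--curvature $\psi=\nabla_\theta^p-\nabla_{\theta^p}$ has image $D$ at every point \cite[Theorem 3.2]{Ka}. Such fields $\theta$ exist locally on $\mathcal A_g$, since its tangent bundle is ${\rm Sym}^2E^\vee$.

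\smallskip
(b) Let $\mathbf G$ be the Zariski closure of the monodromy group of the smooth locus of an irreducible subvariety $V$. It is connected because the level $3$ congruence subgroup is neat, and it is semisimple. The period map takes values in one orbit of $\mathbf G({\mathbb R})^+$, and the image of this orbit in $\mathcal A_g$ is a weakly special subvariety containing $V$ \cite[3.6, 3.7]{Mo}. The corresponding $\mathbf G(\C)$--orbit is its compact dual, a projective variety of the same dimension.

\begin{proof}[Proof of Theorem \ref{t:Ag}]
Cover $\mathcal A_g$ by finitely many affine charts, each carrying a field $\theta$ as in (a) and a basis of $\mathcal H$ whose first $g$ vectors span $E$. These data can be reduced modulo all large $p$. We measure the degrees of functions in fixed affine embeddings. One application of $\theta$ or $\nabla_\theta$ raises degrees by $O(1)$, so the entries of $\psi$ have degree $O(p)$. By (a), the entries in the last $g$ rows of $\psi$ cut out the finite set of superspecial points. Call these entries the {\it defining equations}. By B\'ezout's theorem, a fixed subvariety of dimension less than $r$ has $O(p^{r-1})$ superspecial points.

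We may therefore replace $V$ by a smooth affine open subset which lies in one chart and has \'etale coordinates. Let $\partial_1,\dots,\partial_r$ be the coordinate vector fields and $\nabla_i$ the covariant derivatives. Let $e$ be the section of $\Lambda=\bigwedge^g\mathcal H$ given by the basis of $E$. Fix a large integer $K$, now independent of $p$, and put
$$ m=\Bigl\lfloor\bigl(K^{r+1}/(r+1)!\bigr)^{1/r}\Bigr\rfloor\,. $$

Since $V$ is not weakly special, (b) shows that the $\mathbf G(\C)$--orbit of $[e]$ is a projective variety of dimension at least $r+1$. So $e$ is a highest weight vector, and the orbit of $e^K$ spans an irreducible local system $\mathcal W\subset{\rm Sym}^K\Lambda$ of which $e^K$ is a holomorphic section. The rank of $\mathcal W$ is the value at $K$ of the Hilbert function of the orbit. It is at least $\binom{K+r+1}{r+1}>m^r$.

Let $\mathcal N$ be the span over $\overline{\Q}(V)$ of the vectors $\nabla^\alpha(e^K)$, $|\alpha|<m$. It lies in $\mathcal W$ and has dimension at most $m^r$. By irreducibility it contains no nonzero $\nabla$--stable subspace. Consider its annihilator $\mathcal N^\perp$ in the space of forms of degree $K$ on $\Lambda$. By Leibniz's rule, every $Q\in\mathcal N^\perp$ satisfies
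\begin{equation}\label{f:Qe}
 (\nabla^\alpha Q)(e)=0\,,\qquad|\alpha|<m\,.
\end{equation}
The covariant derivatives of all orders of elements of $\mathcal N^\perp$ span all forms of degree $K$, because their common annihilator is a $\nabla$--stable subspace of $\mathcal N$. Clearing denominators, we find forms $Q_1,\dots,Q_b$, regular on $V$ and satisfying (\ref{f:Qe}), finitely many of whose derivatives generically span all forms of degree $K$. For $p>p_0(V,K)$ these properties persist on $V_p$, which is smooth and irreducible.

Let $v$ be the exterior product of $g$ general constant linear combinations of the columns of $\psi$, restricted to $V_p$. It has degree $O(p)$. It generates $\bigwedge^gD$ at the generic point and at every superspecial point. As $D$ is horizontal, $\nabla_iv=\gamma_iv$ with $\gamma_i$ regular at these points. So for every form $Q$ of degree $K$,
\begin{equation}\label{f:Qv}
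 \partial_i(Q(v))=(\nabla_iQ)(v)+K\gamma_iQ(v)\,.
\end{equation}
If all $Q_j(v)$ were zero, then by (\ref{f:Qv}) all derivatives of the $Q_j$ would vanish on $v$, forcing $v=0$. Hence $\Psi=Q_j(v)\ne0$ for some $j$.

At a superspecial point $v$ is proportional to $e$. By (\ref{f:Qe}) and (\ref{f:Qv}), all $\partial^\alpha\Psi$ with $|\alpha|<m$ vanish there. For $p>m$ this means that $\Psi$ has multiplicity at least $m$ at that point. The degree of $\Psi$ is $O(Kp)+O_K(1)$.

The defining equations have finitely many common zeros. Hence $r-1$ general linear combinations of them cut the hypersurface $\Psi=0$ of $V_p$ in a finite set. Every superspecial point lies in this set, with intersection multiplicity at least $m$. By B\'ezout's inequality, for $p>p_0(V,K)$ the number of superspecial points is
$$ \ll_V\frac{Kp\cdot p^{r-1}}{m}\ll_VK^{-1/r}p^r\,. $$
Since $K$ is arbitrary, the theorem follows.
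\end{proof}

\begin{corollary}
For fixed $g\ge4$, the number of smooth curves of genus $g$ over $\overline{\F}_p$ with superspecial Jacobian is $o(p^{3g-3})$.
\end{corollary}
\begin{proof}
The closure of the Jacobian locus has dimension $3g-3<\dim\mathcal A_g$, and its monodromy is Zariski dense in ${\rm Sp}_{2g}$. So it is not weakly special. Every smooth curve lifts to characteristic zero, and it remains to apply Theorem \ref{t:Ag} and Torelli's theorem.
\end{proof}

\begin{remark}
We do not expect the exponent $2/3$ to be sharp. The constant in Proposition \ref{p:main} is effective, but Lemma \ref{l:mod} gives no explicit value of $N_0$. Our proof of Theorem \ref{t:Ag} gives no rate of decay.
\end{remark}

\end{document}
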